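\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{disc}[thm]{Discussion}
\newtheorem*{assum}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\wind}{wind}

\begin{document}

\title{The Paulsen problem, balanced frames and Morse theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
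Using an index estimate for non-minimal critical points we show that an
$\eps$-nearly equal norm Parseval frame becomes an exact one after moving
\emph{each} vector by at most $C\sqrt\eps$ times its length. The constant depends
neither on the dimension $d$ nor on the number of vectors. In particular the
Paulsen problem has the optimal answer $O(\eps d)$ for all parameters.

If the redundancy is bounded away from one, the correction is also of order
$\sqrt\eps$ in the operator norm. We prove the same estimates for fusion frames
and for the operator version of the problem, under a dimension condition which
cannot be omitted.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bott's computation of the stable homotopy groups of the classical groups, in the
form given to it by Milnor \cite{M}, rests on one observation: a geodesic which is
not shortest has large index. Such a critical point cannot stop a descent towards
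the minima of the energy. Eschenburg and Hanke \cite{EH} carried out this descent
with parameters and thereby deformed clutching functions into Clifford modules.
Their index estimates \cite[Section 5]{EH} add up differences of eigenvalues, and a
balancing condition on the winding number ensures that the sum is large.

In the present paper we apply this idea to a metric question. We count negative
eigenvalues of the Hessian with their size. A large index then also limits the
\emph{distance} which has to be travelled in order to reach a minimum.

Recall that the columns $u_1,\dots,u_N$ of a real or complex $(d\times N)$-matrix
$U$ form an \emph{equal norm Parseval frame} if $UU^*=I$ and $|u_i|^2=d/N$ for all
$i$. Suppose that both equations hold up to a factor $1\pm\eps$. The \emph{Paulsen
problem} asks how far $U$ can be from an exact solution $V$. Traditionally the
distance is measured by $\sum_i|u_i-v_i|^2$, and no bound can be better than a
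multiple of $\eps d$, see \cite{CC,KLLR}.

The first estimates \cite{BC,CFM} depended on $N$. Kwok, Lau, Lee and Ramachandran
\cite{KLLR} proved the bound $O(\eps d^{13/2})$ by operator scaling and random
perturbation, and Hamilton and Moitra \cite{HM} improved it to $O(\eps d^2)$.
Ramachandran \cite{R} reached the optimal order under restrictions on the
parameters. These results concern the sum of the squared displacements. They leave
open whether some vectors have to move much further than the average, and whether
the displacements can add up along some direction.

We will show that there is an absolute constant $C$ such that, for all $N>d$, one
can achieve simultaneously
\begin{equation}\label{intro}
 |u_i-v_i|\le C\sqrt{\eps\,\frac dN}\quad\text{for every } i,
 \qquad\qquad
 \|U-V\|\le C\sqrt{\eps\,\frac N{N-d}}\,,
\end{equation}
where $\|\cdot\|$ is the operator norm, see Theorem \ref{frames}. Squaring and
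summing the first inequality gives $C^2\eps d$. Neither estimate in \eqref{intro}
seems to have been known.

The paper \cite{KLLR} also treats an operator version of the problem, with bounds
that lose powers of the size of the matrices. We obtain dimension free bounds here
as well, see Theorem \ref{operators}. For example, a quantum channel with $k\ge3$
Kraus operators which is unital up to $\eps$ lies within $C\sqrt\eps$, in the
diamond norm, of a unital channel with $k$ Kraus operators.

For the proof we minimize the defect $\|UU^*-I\|$ plus a small penalty for leaving
the initial frame. Suppose that the defect is not yet small at the minimum. Then the
minimum is an almost critical point of a function $\tr(\xi UU^*)$ with $\xi$
traceless. The eigenvalues of the Hessian of this function are differences of
eigenvalues of two Hermitian matrices. Near balance forces their negative part to be
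so large that the penalty cannot compensate for it, which is absurd at a minimum.

The paper has the following structure. Section \ref{recoll} sets up a notion of
balanced matrices which covers all cases at once. In Section \ref{smooth} we replace
the operator norm by a smooth function with small Laplacian. Section \ref{weighted}
introduces the weighted index and bounds it from above at a minimum, and Section
\ref{lower} bounds it from below. The two bounds are compared in Section
\ref{deform}, which contains the main result, Theorem \ref{main}. In Section
\ref{paulsen} we derive the statements above, give examples for their sharpness and
discuss the origin of the tools.

\section{Recollections on frames}\label{recoll}

Let $\K\in\{\R,\C\}$. We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the
operator norm, the Frobenius norm and the trace norm, without normalization. Spaces
of matrices are regarded as Euclidean spaces with
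$\ip AB=\operatorname{Re}\tr(A^*B)$. For linear maps \emph{between} such spaces, the
trace $\Tr$, the rank and the three norms refer to this real structure. The letter
$C$ stands for absolute constants.

Fix positive integers $d,r,k,m$ and put
\[
 N=rkm,\qquad t=d/N,\qquad w=d/r=tkm .
\]
We write $U\in\K^{d\times N}$ as a row of $r$ \emph{blocks} $U_i\in\K^{d\times km}$,
and each block as a row of $k$ matrices $U_{ij}\in\K^{d\times m}$. Let
$\cA\subset\K^{N\times N}$ be the algebra of block diagonal matrices with components
$b_1,\dots,b_r\in\K^{m\times m}$, where each $b_i$ is repeated $k$ times. The
orthogonal projection $E$ onto $\cA$ preserves traces and adjoints, and
$E(bAb')=bE(A)b'$ for $b,b'\in\cA$. The $i$-th component of $E(U^*X)$ is
$\frac1k\sum_jU_{ij}^*X_{ij}$.

\begin{defn}
The matrix $U$ is \emph{$\eps$-balanced} if
\[
 \|UU^*-I\|\le\eps\qquad\text{and}\qquad\|E(U^*U)-tI\|\le\eps t .
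\]
It is \emph{balanced} if this holds with $\eps=0$.
\end{defn}

\begin{ex}\label{cases}
For $k=m=1$ the blocks are the columns, and the balanced matrices are the equal norm
Parseval frames. They exist for all $N\ge d$ by the Schur--Horn theorem. For $k=1$ we
obtain tight fusion frames consisting of $r$ subspaces of dimension $m$ with equal
weights. For $r=1$ we obtain the doubly stochastic operators of \cite{KLLR}.
\end{ex}

Put $\beta=m/(kd)$ if $m>1$, and $\beta=0$ if $m=1$.

\begin{assum}
Up to the end of Section \ref{deform} we fix $\gamma\in(0,1)$ and suppose that
\begin{equation}\label{hyp}
 \beta\le\tfrac12\qquad\text{and}\qquad t+\beta\le1-\gamma .
\end{equation}
\end{assum}

In particular $d\le N$ and $m/k\le d$. For $m>1$ the second inequality reads
$d^2+rm^2\le(1-\gamma)\,dN$. Thus there are definitely more variables than
equations.

We will keep one of the two balancing conditions exact and work on
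\[
 \cM=\{U\in\K^{d\times N}:E(U^*U)=tI\}.
\]
Stacking $U_{i1},\dots,U_{ik}$ vertically shows that $\cM$ is a product of $r$
rescaled Stiefel manifolds, one for each block. The normal space at $U$ consists of
the matrices $U\nu$ with $\nu=\nu^*\in\cA$. Hence every $X$ with $E(U^*X)=0$ is a
tangent vector. On $\cM$ we have $\|U_i\|_2^2=w$ and $\tr(UU^*-I)=0$.

\begin{lem}\label{normalize}
Let $U$ be $\eps$-balanced, $\eps\le\frac12$. Then there is $U'\in\cM$ with
\[
 \|U'U'^*-I\|\le4\eps,\qquad\|U'-U\|\le2\eps,\qquad\|U_i'-U_i\|_2\le2\eps\sqrt w .
\]
\end{lem}

\begin{proof}
Put $b=E(U^*U)/t$ and $U'=Ub^{-1/2}$. The last two estimates follow from
$\|b^{-1/2}-I\|\le\eps$. The spectrum of $U'U'^*=Ub^{-1}U^*$ lies between
$\frac{1-\eps}{1+\eps}$ and $\frac{1+\eps}{1-\eps}$, which gives the first one.
\end{proof}

We will also meet matrices which consist of only $r'\le r$ of the blocks and have
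$N'=r'km$ columns. For these we use the symbols $\cA$ and $E$ in the obvious sense,
while $t$, $w$ and $N$ keep their values.

\section{Smoothing the operator norm}\label{smooth}

Let $n\ge d$. Let $G\in\K^{d\times n}$ be a random matrix whose real coordinates are
independent centered Gaussians of variance $1/n$. For $\K=\R$ Gordon's inequality
gives $\mathbb E\|G\|\le1+\sqrt{d/n}$, see \cite[Theorem II.13]{DS}. Hence
$\mathbb E\|G\|\le4$ for both fields. For $s>0$ put
\[
 \Psi^n_s(A)=\mathbb E\|A+sG\|,\qquad A\in\K^{d\times n}.
\]

\begin{lem}\label{psi}
The function $\Psi=\Psi_s^n$ is smooth and convex, and it satisfies
\begin{enumerate}[(a)]
\item $\|A\|\le\Psi(A)$ and $\Psi(0)\le\Psi(A)\le\Psi(0)+\|A\|$, where
      $\Psi(0)\le4s$;
\item $\|\nabla\Psi\|_1\le1$;
\item $\Tr\Hess\Psi\le4n/s$.
\end{enumerate}
For $n=d$ the gradient at a Hermitian matrix is Hermitian.
\end{lem}

\begin{proof}
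Being the convolution of a norm with a Gaussian, $\Psi$ is smooth, convex and even.
It is $1$-Lipschitz for the operator norm. Together with Jensen's inequality this
gives (a) and (b). The heat equation says that
\[
 \partial_s\Psi_s^n=\frac sn\,\Tr\Hess\Psi_s^n ,
\]
and $|\partial_s\Psi_s^n|\le\mathbb E\|G\|\le4$. This proves (c). For $n=d$ we have
$\Psi(A^*)=\Psi(A)$, which implies the last claim.
\end{proof}

\section{The weighted index}\label{weighted}

\begin{defn}
Let $T=T_+-T_-$ be a symmetric operator on a Euclidean space, decomposed into its
positive and negative parts. Its \emph{weighted index} is $\wind(T)=\Tr T_-$.
\end{defn}

If $T\ge-S$ with $S\ge0$, then
\begin{equation}\label{mono}
 \wind(T)\le\Tr S ,
\end{equation}
as one sees by taking the trace over the negative eigenspaces of $T$.

A quadratic form which is non-negative on the kernel of a linear map has index at
most the dimension of the target. We need a weighted version of this fact which
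tolerates errors. The following commutator estimate is standard.

\begin{lem}\label{comm}
Let $g(x)=(1+x)/\sqrt{1+x^2}$. Then $\|[S,g(M)]\|_1\le C\|[S,M]\|_1$ for all
symmetric operators $S,M$.
\end{lem}

\begin{proof}
Since $g'$ and $g''$ are square integrable, we have $g'(x)=\int e^{iyx}h(y)\,dy$
with $h\in L^1(\R)$. After complexification,
\[
 g(M)=g(0)+\int\frac{e^{iyM}-1}{iy}\,h(y)\,dy .
\]
Now use $\|[S,e^{iyM}]\|_1\le|y|\,\|[S,M]\|_1$.
\end{proof}

\begin{prop}\label{upper}
Let $T,T_1,T_2$ be symmetric operators on Euclidean spaces $\cH,\cH_1,\cH_2$. Let
$Y:\cH\to\cH_1$ and $L:\cH\to\cH_2$ be linear with $LL^*=1$, and put
\[
 e=\|YT-T_1Y\|_1+(1+\|Y\|)\,\|LT-T_2L\|_1 .
\]
Suppose that there are operators $Z\ge0$ on $\cH_1$ and $Z'\ge0$ on $\cH$ with
\begin{equation}\label{second}
 \ip X{TX}+\ip{YX}{ZYX}+\ip X{Z'X}\ge0\qquad\text{for all }X\in\ker L .
\end{equation}
Then
\[
 \wind(T)-\wind(T_1)-\wind(T_2)\le\Tr Z+\Tr Z'+Ce .
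\]
\end{prop}

\begin{proof}
The projection onto $\ker L$ is $\Gamma=1-L^*L$, and
$\|[\Gamma,T]\|_1\le2\|LT-T_2L\|_1$. Hence $Y_0=Y\Gamma$ satisfies
$\|Y_0T-T_1Y_0\|_1\le2e$. Put
\[
 F=(1+Y_0^*Y_0)^{-1/2},\qquad W=Y_0F,\qquad
 M=\begin{pmatrix}0&Y_0^*\\ Y_0&0\end{pmatrix}.
\]
The first column of $g(M)$ has the entries $F$ and $W$. Lemma \ref{comm}, applied
with $S=T\oplus T_1$, shows that $FT-TF$ and $WT-T_1W$ have trace norm at most $Ce$.

We have $F^2+W^*W=1$. Furthermore $F$ commutes with $\Gamma$ and is the identity on
the range of $L^*$. Therefore $F_0=\Gamma F$ is symmetric and
\[
 F_0^2+W^*W+L^*L=1 .
\]
In particular $F_0$, $W$ and $L$ are contractions. Multiplying this identity by $T$
and using the commutator estimates we find
\[
 T=F_0TF_0+W^*T_1W+L^*T_2L+Q,\qquad Q=Q^*,\quad\|Q\|_1\le Ce .
\]
The range of $F_0$ lies in $\ker L$, and $YF_0=W$. Thus \eqref{second} gives
$F_0TF_0\ge-W^*ZW-F_0Z'F_0$. Altogether
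\[
 T\ge-W^*\big(Z+(T_1)_-\big)W-F_0Z'F_0-L^*(T_2)_-L-|Q| ,
\]
and the claim follows from \eqref{mono}.
\end{proof}

\section{Lower bounds for the weighted index}\label{lower}

Let $U\in\K^{d\times N'}$ consist of $r'\le r$ blocks and satisfy $E(U^*U)=tI$. Let
$\xi\in\K^{d\times d}$ and $\nu\in\cA$ be Hermitian, and put
\begin{equation}\label{Delta}
 \Delta=\xi U-U\nu .
\end{equation}
The equation $\Delta=0$ says that $U$ is a critical point of $\tr(\xi UU^*)$ on the
product of Stiefel manifolds, with Lagrange multiplier $\nu$. We consider the
symmetric operators
\begin{equation}\label{Ts}
\begin{aligned}
 TX&=\xi X-X\nu&&\text{on }\cH=\K^{d\times N'},\\
 T_1B&=\xi B-B\xi&&\text{on }\cH_1=\K^{d\times d},\\
 T_2b&=\nu b-b\nu&&\text{on }\cH_2=\cA .
\end{aligned}
\end{equation}
The first one is half the Hessian. The other two account for the directions which
are lost to the two balancing conditions.

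\begin{prop}\label{index}
Suppose that $\|UU^*-I\|\le\eta:=\gamma/40$ and $\tr\xi=0$. Then
\[
 \wind(T)-\wind(T_1)-\wind(T_2)\ge N\Big(\frac\gamma{16}\|\xi\|_1-4\|\Delta U^*\|_1\Big).
\]
\end{prop}

\begin{proof}
Since $tN'=\tr UU^*\ge(1-\eta)d$, we have
\begin{equation}\label{Nprime}
 N/2\le N'\le N,\qquad d/N'\le t+2\eta .
\end{equation}
Let $\mu$ and $\mu'$ be the eigenvalue distributions of $\xi$ and $\nu$, normalized
as probability measures. We first compare them on convex functions. We claim that
\begin{equation}\label{jensen}
 \int f\,d\mu'\ge\int f\,d\mu-\rho,\qquad
 \rho:=\frac{4\eta\|\xi\|_1+2\|\Delta U^*\|_1}d ,
\end{equation}
for every convex $1$-Lipschitz function $f:\R\to\R$.

We may assume $f(0)=0$. Let $e_a$ be an orthonormal eigenbasis of $\xi$ with
eigenvalues $\xi_a$, and put $z_a=U^*e_a$. Then $|z_a|^2\in[1-\eta,1+\eta]$ and
$\sum_a|z_a|^2=tN'$. By \eqref{Delta},
\[
 z_a^*\nu z_a=\xi_a|z_a|^2-e_a^*\Delta U^*e_a .
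\]
As $f(\nu)\in\cA$ and $E(U^*U)=tI$, Jensen's inequality yields
\[
 tN'\int f\,d\mu'=\tr\big(Uf(\nu)U^*\big)=\sum_az_a^*f(\nu)z_a
 \ge\sum_a|z_a|^2f(\xi_a)-\|\Delta U^*\|_1 .
\]
The weights $|z_a|^2/(tN')$ differ from $1/d$ by at most $4\eta/d$, and
$|f(\xi_a)|\le|\xi_a|$. This proves \eqref{jensen}.

For probability measures $\mu_1,\mu_2$ with distribution functions $F_1,F_2$ put
\[
 D(\mu_1,\mu_2)=\iint(y-x)_+\,d\mu_1(x)\,d\mu_2(y)=\int_\R F_1(1-F_2).
\]
The eigenvalues of the operators \eqref{Ts} are differences of eigenvalues of $\xi$
and $\nu$. Up to the common factor $\dim_\R\K\in\{1,2\}$, we therefore have
\[
 \wind(T)=dN'D(\mu,\mu'),\qquad\wind(T_1)=d^2D(\mu,\mu),\qquad
 \wind(T_2)\le\beta\,dN'D(\mu',\mu').
\]
The last inequality is trivial for $m=1$, where $T_2=0$. For $m>1$ its left hand
side equals $m^2\sum_iD(\mu'_i,\mu'_i)$, where $\mu'_i$ is the eigenvalue
distribution of the $i$-th component of $\nu$. Now $\mu'$ is the average of the
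$\mu'_i$, the function $F\mapsto F(1-F)$ is concave, and $r'm^2=\beta dN'$.

Applying \eqref{jensen} to $f(y)=\int(y-x)_+\,d\mu(x)$ gives
\[
 D(\mu,\mu')\ge D(\mu,\mu)-\rho .
\]
Let $F$ and $F'$ be the distribution functions of $\mu$ and $\mu'$. Then
$\int(F-F')$ is the mean of $\mu'$ minus the mean of $\mu$. Hence \eqref{jensen}
with $f(y)=y$ gives
\[
 2D(\mu,\mu')-D(\mu,\mu)-D(\mu',\mu')=\int(F-F')+\int(F-F')^2\ge-\rho .
\]
We add these two inequalities with the non-negative weights $1-2\beta$ and $\beta$:
\[
 D(\mu,\mu')-\beta D(\mu',\mu')\ge(1-\beta)D(\mu,\mu)-\rho .
\]
By \eqref{hyp} and \eqref{Nprime} we have $1-\beta-d/N'\ge\gamma/2$. Since $\mu$ has
mean zero,
\[
 D(\mu,\mu)=\frac12\iint|x-y|\,d\mu\,d\mu\ge\frac12\int|x|\,d\mu=\frac{\|\xi\|_1}{2d}.
\]
Up to the factor $\dim_\R\K$, the quantity to be estimated is thus at least
\[
 dN'\Big(\frac\gamma2D(\mu,\mu)-\rho\Big)
 \ge N'\Big(\frac\gamma8\|\xi\|_1-2\|\Delta U^*\|_1\Big).
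\]
The assertion follows from \eqref{Nprime}.
\end{proof}

The linearized balancing conditions almost intertwine the operators \eqref{Ts}. To
make this precise let $\kappa>0$ and define
\begin{equation}\label{YL}
 YX=\kappa^{-1}XU^*\in\cH_1,\qquad LX=t^{-1/2}E(U^*X)\in\cH_2 .
\end{equation}
Then $L^*b=t^{-1/2}Ub$, and hence $LL^*=1$.

\begin{lem}\label{intertwine}
We have $\|YT-T_1Y\|_1\le2d\,\|\Delta\|_1/\kappa$. For every decomposition
$\Delta=\Delta'+\Delta''$ we have
\[
 \|LT-T_2L\|_1\le2N\|\Delta'\|_1+2N\sqrt w\sum_i\|\Delta''_i\|_2 .
\]
\end{lem}

\begin{proof}
Direct computation gives
\[
 (YT-T_1Y)X=\kappa^{-1}X\Delta^*,\qquad(LT-T_2L)X=t^{-1/2}E(\Delta^*X).
\]
The first formula implies the first claim.

For $B\in\cH$ the map $X\mapsto E(B^*X)$ is adjoint to $J_B:\cA\to\cH$,
$b\mapsto Bb$. Evaluating $J_B$ on normalized matrix units we get
\[
 \|J_B\|_2^2=\dim_\R\K\cdot\frac mk\,\|B\|_2^2\le2d\,\|B\|_2^2 .
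\]
If $B$ has rank one, then $J_B$ has rank at most $2N$, and so
$\|J_B\|_1\le2\sqrt{Nd}\,\|B\|_1$. By the singular value decomposition this
inequality holds for all $B$. If $B$ is supported in a single block, then $J_B$ has
rank at most $2dkm$, and so $\|J_B\|_1\le2d\sqrt{km}\,\|B\|_2$. It remains to note
that $\sqrt{Nd/t}=N$ and $d\sqrt{km/t}=N\sqrt w$.
\end{proof}

\section{Deformations of nearly balanced frames}\label{deform}

We now show that the defect can be halved within a distance comparable to its square
root. Constants denoted by $C_\gamma$ depend only on $\gamma$.

\begin{prop}\label{halve}
There is $\delta_0>0$, depending only on $\gamma$, with the following property. Let
$0<\delta\le\delta_0$, and let $U^0\in\cM$ satisfy $\|U^0U^{0*}-I\|\le\delta$. Then
there is $\hat U\in\cM$ with
\[
 \|\hat U\hat U^*-I\|\le\delta/2,\qquad\|\hat U-U^0\|\le C_\gamma\sqrt\delta,\qquad
 \|\hat U_i-U^0_i\|_2\le C_\gamma\sqrt{\delta w}\quad\text{for all }i .
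\]
\end{prop}

\begin{proof}
Put $\alpha=\eta/8=\gamma/320$. Let $\theta\in(0,1)$ be a number, depending only on
$\gamma$, which will be fixed at the end. We set
\[
 s=\frac\delta{16},\qquad\lambda=\theta\sqrt\delta,\qquad
 \sigma=\frac{\sqrt\delta}{\alpha\theta},\qquad\kappa=\sqrt{\theta\delta} .
\]
Thus $\lambda\sigma=\delta/\alpha$, $\lambda/\sigma=\alpha\theta^2$ and
$\lambda/\kappa=\sqrt\theta$. We take $\delta_0$ so small that $\delta\le\alpha$ and
$\sqrt{5\alpha}+5\sigma\le\sqrt{6\alpha}$.

\medskip\noindent\emph{Step 1: The functional.}
The matrices $P_i=U_i^0U_i^{0*}$ are positive, with $\tr P_i=w$ and
$\sum_iP_i\le2I$. For $V\in\K^{d\times N}$ put
\[
 \Omega(V)=\frac1w\sum_i\|V_i-U_i^0\|_2^2\,P_i
\]
and
\[
 \Phi(V)=\Psi^d_s(VV^*-I)+\lambda\,\Psi^N_\sigma(V-U^0)
 +\lambda\sigma\,\Psi^d_\alpha\big(\Omega(V)/\sigma^2\big).
\]
Let $\hat U$ minimize $\Phi$ on the compact set of all $V\in\cM$ with
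\begin{equation}\label{box}
 \|V_i-U_i^0\|_2\le\sigma\sqrt w\qquad\text{for all }i .
\end{equation}
Write $A=\hat U\hat U^*-I$ and $R=\hat U-U^0$. We have $\Phi(\hat U)\le\Phi(U^0)$.
By Lemma \ref{psi}(a), each of the three summands of $\Phi(\hat U)$ therefore
exceeds its value at the argument $0$ by at most $\delta$. It follows that
\begin{equation}\label{apriori}
 \|A\|\le2\delta,\qquad\|R\|\le4\sigma+\delta/\lambda\le5\sigma,\qquad
 \|\Omega(\hat U)\|\le5\alpha\sigma^2 .
\end{equation}
In view of \eqref{box} and \eqref{apriori} it only remains to prove
$\|A\|\le\delta/2$. Assume that $\|A\|>\delta/2$.

\medskip\noindent\emph{Step 2: The free blocks.}
Call a block of $\hat U$ \emph{frozen} if equality holds for it in \eqref{box}, and
\emph{free} otherwise. The sum of the $P_i$ over the frozen blocks is at most
$\Omega(\hat U)/\sigma^2\le5\alpha I$. Hence the frozen blocks of $\hat U$ form a
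matrix of norm at most $\sqrt{5\alpha}+\|R\|\le\sqrt{6\alpha}$. Let
$U\in\K^{d\times N'}$ be the matrix of the free blocks. Then
\[
 \|UU^*-I\|\le2\delta+6\alpha\le\eta .
\]
From now on we keep the frozen blocks fixed, and $i$ runs over the free blocks. Then
$U$ is a local minimum of $\Phi$ on the corresponding product of Stiefel manifolds.

\medskip\noindent\emph{Step 3: The first variation.}
Let $\xi=\nabla\Psi_s^d(A)$, and let $\zeta$ consist of the free blocks of
$\nabla\Psi^N_\sigma(R)$. Put
\[
 \omega=\nabla\Psi^d_\alpha\big(\Omega(\hat U)/\sigma^2\big),\qquad
 c_i=\ip\omega{P_i}/w .
\]
By Lemma \ref{psi}, $\xi$ and $\omega$ are Hermitian, $\|\zeta\|_1\le1$, and
\begin{equation}\label{ci}
 w\sum_i|c_i|\le\Big\langle|\omega|,\sum_iP_i\Big\rangle\le2 .
\end{equation}
The gradient of $\Phi$ is normal to the manifold. So there is a Hermitian
$\nu\in\cA$ with
\[
 2\xi U+\lambda\zeta+\frac{2\lambda}\sigma(c_iR_i)_i=2U\nu .
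\]
We subtract the same multiple of the identity from $\xi$ and $\nu$ so as to achieve
$\tr\xi=0$. This changes neither $\Delta$ in \eqref{Delta} nor the operators
\eqref{Ts}. Since $\tr A=0$, it does not change $\ip\xi A$ either. By convexity,
\[
 \ip\xi A\ge\Psi_s^d(A)-\Psi_s^d(0)\ge\|A\|-\delta/4\ge\|A\|/2 ,
\]
and hence $\|\xi\|_1\ge1/2$.

Using \eqref{box} we can write $\Delta=\Delta'+\Delta''$ with
\[
 \|\Delta'\|_1\le\lambda/2,\qquad\|\Delta_i''\|_2\le\lambda|c_i|\sqrt w .
\]
Recall that $\|U\|\le2$ and $\|U_i\|_2=\sqrt w$. Moreover $\Delta''_i$ has rank at
most $km=w/t$. Thus \eqref{ci} gives
\[
 \|\Delta U^*\|_1\le3\lambda,\qquad
 d\,\|\Delta\|_1\le d\Big(\frac\lambda2+\frac{2\lambda}{\sqrt t}\Big)\le3N\lambda .
\]
Proposition \ref{index} now shows that
\begin{equation}\label{below}
 \wind(T)-\wind(T_1)-\wind(T_2)\ge N\Big(\frac\gamma{32}-12\lambda\Big).
\end{equation}
Let $Y$ and $L$ be as in \eqref{YL}. By Lemma \ref{intertwine} and \eqref{ci} we have
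$\|YT-T_1Y\|_1\le6N\lambda/\kappa$ and $\|LT-T_2L\|_1\le5N\lambda$. As
$\|Y\|\le2/\kappa$ and $\kappa\le1$, the error in Proposition \ref{upper} satisfies
\begin{equation}\label{error}
 e\le21N\lambda/\kappa=21N\sqrt\theta .
\end{equation}

\medskip\noindent\emph{Step 4: The second variation.}
At a local minimum the Hessian of the Lagrange function is non-negative on the
tangent space, which contains $\ker L$. For $X\in\ker L$ this means
\begin{multline}\label{hessian}
 0\le2\ip X{TX}+\Hess\Psi^d_s\,[XU^*+UX^*]+\lambda\Hess\Psi^N_\sigma\,[X]\\
 +\frac{2\lambda}\sigma\sum_ic_i\|X_i\|_2^2
 +\frac\lambda{\sigma^3}\Hess\Psi^d_\alpha\,[\dot\Omega X].
\end{multline}
Here the Hessians are taken at the same points as the gradients in Step 3, square
brackets denote evaluation of a quadratic form, $X$ is extended by zero to the frozen
blocks, and
\[
 \dot\Omega X=\frac2w\sum_i\ip{R_i}{X_i}\,P_i .
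\]
Replacing $c_i$ by $|c_i|$ and dividing by $2$ turns \eqref{hessian} into an
inequality of the form \eqref{second}. The operator $Z$ comes from the second term,
and $Z'$ comes from the last three terms.

We have $XU^*+UX^*=\kappa\,(YX+(YX)^*)$, and the map $B\mapsto B+B^*$ has norm $2$.
Lemma \ref{psi}(c) gives
\[
 \Tr Z\le4\kappa^2\cdot4d/s\le256\,N\theta .
\]
For real numbers $a_i$ we have
\[
 \Big\|\sum_ia_iP_i\Big\|_2^2\le\sum_{i,j}a_i^2\tr(P_iP_j)\le2w\sum_ia_i^2 .
\]
With \eqref{box} this yields $\|\dot\Omega X\|_2^2\le8\sigma^2\|X\|_2^2$. Each block
$X_i$ ranges over a space of real dimension at most $2dkm=2Nw$. By Lemma
\ref{psi}(c) and \eqref{ci} we conclude that
\[
 \Tr Z'\le\lambda\,\frac{4N}\sigma+\frac{2\lambda}\sigma\cdot4N
 +\frac\lambda{\sigma^3}\cdot8\sigma^2\cdot\frac{4d}\alpha\le44\,N\theta^2 .
\]

Finally we combine Proposition \ref{upper} with \eqref{below} and \eqref{error}.
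After division by $N$, and using $\lambda\le\theta$, we obtain
\[
 \gamma/32\le C\sqrt\theta
\]
with an absolute constant $C$. This is false if $\theta$ is a sufficiently small
multiple of $\gamma^2$. For this choice of $\theta$ we must have
$\|A\|\le\delta/2$.
\end{proof}

Iteration leads to the main result of this paper.

\begin{thm}\label{main}
For every $\gamma\in(0,1)$ there are $\eps_0,C_\gamma>0$ such that the following
holds over $\R$ and $\C$, for all $d,r,k,m$ which satisfy \eqref{hyp}. If $U$ is
$\eps$-balanced with $\eps\le\eps_0$, then there is a balanced matrix $V$ with
\[
 \|U-V\|\le C_\gamma\sqrt\eps\qquad\text{and}\qquad
 \|U_i-V_i\|_2\le C_\gamma\sqrt\eps\;\|V_i\|_2\quad\text{for all }i .
\]
\end{thm}

\begin{proof}
Let $\eps_0=\delta_0/4$ and $\eps>0$. Lemma \ref{normalize} replaces $U$ by a point
of $\cM$ with defect at most $4\eps$. Starting there, we apply Proposition
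\ref{halve} successively with $\delta=2^{-j}\cdot4\eps$ for $j=0,1,2,\dots$ The
bounds for the displacements form geometric series. Hence the resulting sequence
converges to some $V\in\cM$ with $VV^*=I$, and $V$ satisfies both estimates because
$\|V_i\|_2=\sqrt w$.
\end{proof}

\section{Paulsen theorems}\label{paulsen}

We first consider frames, that is $k=m=1$. In this case the restriction \eqref{hyp}
can be removed by passing to the Naimark complement, as in \cite{CC}. The operator
norm estimate of Theorem \ref{main} is what allows us to keep control of the
individual vectors in this step.

\begin{thm}\label{frames}
There is an absolute constant $C$ with the following property. Let $N\ge d$ and
$\eps>0$, and let $u_1,\dots,u_N\in\K^d$ satisfy
\[
 (1-\eps)I\le\sum_iu_iu_i^*\le(1+\eps)I,\qquad
 (1-\eps)\frac dN\le|u_i|^2\le(1+\eps)\frac dN .
\]
Then there is an equal norm Parseval frame $v_1,\dots,v_N$ with
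\[
 |u_i-v_i|\le C\sqrt{\eps d/N}\qquad\text{for all }i ,
\]
and, if $N>d$, also with $\|U-V\|\le C\sqrt{\eps N/(N-d)}$. In particular
$\sum_i|u_i-v_i|^2\le C^2\eps d$.
\end{thm}

\begin{proof}
If $\eps$ exceeds a fixed positive number, then any equal norm Parseval frame will
do, by the triangle inequality. Hence for $N\ge2d$ the claim follows, for all
$\eps>0$, from Theorem \ref{main} with $\gamma=1/2$.

Let $d\le N<2d$ and $\eps\le1/2$. We replace $U$ by $(UU^*)^{-1/2}U$. This moves the
matrix, and each column, by at most $2\eps$, which is admissible since $t>1/2$. Now
$UU^*=I$ and $\big||u_i|^2-t\big|\le4\eps t$. If $N=d$, then $U$ is unitary and we
are done.

Otherwise let $d'=N-d$ and $t'=d'/N$. Complete $U$ to a unitary matrix by adding the
rows of $W\in\K^{d'\times N}$. Its columns satisfy $|w_i|^2=1-|u_i|^2$. Thus $W$ is
$\eps'$-balanced, where $\eps't'=4\eps t$. Since $N\ge2d'$, the first case provides a
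balanced $W'$ with
\[
 \|W-W'\|\le C\sqrt{\eps'},\qquad|w_i-w_i'|\le C\sqrt{\eps't'} .
\]
The projections $P=I-W^*W=U^*U$ and $P'=I-W'^*W'$ have rank $d$. All diagonal entries
of $P'$ are equal to $t$. For the standard basis vectors $e_i$ we have
\[
 |(P-P')e_i|\le|w_i-w_i'|+\|W-W'\|\,|w_i'|\le C\sqrt{\eps t},\qquad
 \|P-P'\|\le C\sqrt{\eps'} .
\]
As $P$ and $P'$ have equal rank, $\K^N$ is the orthogonal sum of invariant subspaces
of two kinds: a subspace on which $P=P'$, and planes on which $P$ and $P'$ project
onto two lines forming an angle $\varphi\in(0,\pi/2]$. Rotating each plane by its
angle we obtain a unitary $Q$ with $Q^*PQ=P'$. From $2-2\cos\varphi\le2\sin^2\varphi$
we get
\[
 (Q-I)^*(Q-I)\le2(P-P')^2 .
\]
Put $V=UQ$. Then $VV^*=I$ and $V^*V=P'$, so $V$ is balanced. Furthermore
$|u_i-v_i|\le\sqrt2\,|(P-P')e_i|$ and $\|U-V\|\le\sqrt2\,\|P-P'\|$. Since
$\eps'=4\eps d/(N-d)$, this proves both estimates.
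\end{proof}

For fusion frames, Theorem \ref{main} applies with $\gamma=1/4$ whenever $m\le d/2$
and $rm\ge4d$. In the case $r=1$ it reads as follows.

\begin{thm}\label{operators}
Let $m\le d$ and $d^2+m^2\le(1-\gamma)kdm$. Let $U_1,\dots,U_k\in\K^{d\times m}$
satisfy
\[
 \Big\|\sum_jU_jU_j^*-I\Big\|\le\eps,\qquad
 \Big\|\frac md\sum_jU_j^*U_j-I\Big\|\le\eps ,
\]
where $\eps\le\eps_0(\gamma)$. Then there are $V_1,\dots,V_k$ which satisfy these
conditions with $\eps=0$, such that
\[
 \Big\|\sum_j(U_j-V_j)(U_j-V_j)^*\Big\|\le C_\gamma\,\eps .
\]
In particular $\sum_j\|U_j-V_j\|_2^2\le C_\gamma\,\eps d$. For square matrices this
holds for all $k\ge3$, with absolute constants.
\end{thm}

\begin{proof}
We have $t+\beta\le(d^2+m^2)/(kdm)\le1-\gamma$. The hypothesis forces $k\ge3$, and so
$\beta\le1/3$. Hence Theorem \ref{main} applies. For $m=d$ we may take $\gamma=1/3$.
\end{proof}

If $U_1^*,\dots,U_k^*$ are the Kraus operators of a quantum channel, then
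$(U_1\ \cdots\ U_k)^*$ is its Stinespring isometry. The diamond distance of two
channels is at most twice the distance of their Stinespring isometries. This gives
the statement about nearly unital channels made in the introduction.

The following examples show the limits of these results.

\begin{ex}
\emph{The exponent $1/2$ is optimal.} For $0<\varphi\le\pi/6$ consider in $\R^2$ the
vectors
\[
 u_{1,2}=\tfrac1{\sqrt2}(\cos\varphi,\pm\sin\varphi),\qquad
 u_3=u_4=\tfrac1{\sqrt2}(0,1).
\]
They are $\eps$-balanced with $\eps=\sin^2\varphi$. If $v_1,\dots,v_4\in\R^2=\C$ are
balanced, then the four numbers $v_i^2$ have equal modulus and sum zero, so they form
two antipodal pairs. Hence $v_1$ is orthogonal to some $v_j$. But
$|\ip{u_1}{u_j}|\ge\frac12\sin\varphi$ for all $j$. Therefore
$\max_i|u_i-v_i|\ge\sqrt{\eps/8}$.
\end{ex}

\begin{ex}
\emph{The operator norm estimate must depend on the redundancy.} Let $N=d+1$, and let
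$z\in\K^N$ have $\ell$ entries $\ell^{-1/2}$ and all other entries zero. Choose $U$
with $UU^*=I$ and $U^*U=I-zz^*$. It is $(2/\ell)$-balanced. A balanced $V$ satisfies
$V^*V=I-z'z'^*$, where all entries of $z'$ have modulus $N^{-1/2}$. Since $Uz=0$, we
get $\|U-V\|\ge|Vz|\ge\sqrt{1-\ell/N}$. For fixed $\ell$ this tends to $1$ as
$N\to\infty$.
\end{ex}

\begin{ex}\label{kronecker}
\emph{The threshold $t+\beta=1$ cannot be raised.} Let $r=1$, $k=2$ and $d=m+1$ with
$m>1$. Then $\beta<1/2$ and $t+\beta=1+1/(2dm)$.

Let $(V_1,V_2)$ be balanced, and let $S$ be the multiset of eigenvalues of
$V_1^*V_1$. Comparing the spectra of $V_1V_1^*$ and $I-V_2V_2^*$ gives
$S\cup\{0\}=(S-\frac1m)\cup\{1\}$. This forces $S=\{\frac1m,\frac2m,\dots,1\}$, and
so $\|V_1\|_2^2=d/2$.

On the other hand let $m\ge1/\eps$ and $p_a=\max(0,1-a\eps)$. Define
\[
 U_1e_a=\sqrt{p_a}\,e_a,\qquad U_2e_a=\sqrt{1-p_a}\,e_{a+1},\qquad a=1,\dots,m .
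\]
Then $U_1^*U_1+U_2^*U_2=I$ and $U_1U_1^*+U_2U_2^*=\diag(1+p_a-p_{a-1})$. Thus $U$ is
$\eps$-balanced, while $\|U_1\|_2^2\le1/\eps$. Consequently
$\|U-V\|_2\ge\sqrt{d/2}-\sqrt{1/\eps}$. For large $m$ even the Frobenius bound
$O(\eps d)$ fails.
\end{ex}

\begin{disc}
We close by relating the argument to earlier work.

The proofs in \cite{KLLR,HM,R} perturb the frame and then move it inside an orbit of
a complex or real reductive group, by operator scaling or by passing to radial
isotropic position. The idea of using a random perturbation to gain room is due to
\cite{KLLR}. Here randomness enters only through the function $\Psi$, and no scaling
is used. For the Frobenius bound $O(\eps d)$ we claim no priority in the ranges
covered by \cite{R} or by its continuations. The results put forward as new are the
estimates \eqref{intro} and Theorems \ref{main} and \ref{operators}.

Benedetto and Fickus \cite{BF} used the second variation to show that all local
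minima of the frame potential are tight frames. The Morse theory of the norm square
of a moment map is due to Kirwan \cite{K}. Neither result is concerned with the
distance to the minima. Proposition \ref{index} plays the role of the index estimates
in \cite[Section 5]{EH}, with the inequality \eqref{jensen} in place of the bound on
the winding number. Adding a distance penalty goes back to Ekeland \cite{E}, and
Gaussian smoothing is a familiar device in convex optimization \cite{NS}. The
freezing of blocks is borrowed from discrepancy theory, see for example \cite{LM}.

We have not tried to optimize the constants, and we do not claim an efficient
algorithm. For $m>1$ we do not know the optimal growth of $C_\gamma$ as
$\gamma\to0$, nor whether the condition $\beta\le1/2$ is needed.
\end{disc}

\end{document}
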